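# Holomorphic connections on bundles which are not topologically flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a vector bundle with a holomorphic connection on a smooth complex projective variety whose underlying topological bundle carries no flat structure. Thus Atiyah's question has a negative answer even if one may change the holomorphic structure of the bundle.

**Table of contents**

1. Introduction
2. Connections along a factor
3. A connection on the square of a curve
4. Flat bundles and the flip

## 1. Introduction

Holomorphic connections were studied in [Atiyah, 1957]. On a compact Kähler manifold such a connection forces the rational Chern classes to vanish, as a flat one does, and Atiyah asked whether the bundle then also has a flat holomorphic connection. The answer is positive under conditions on the Harder–Narasimhan filtration of the tangent bundle [Biswas, 1996, 1998], on Calabi–Yau manifolds [Biswas–Dumitrescu, 2023], and on rationally connected varieties, see [Biswas–Singh, 2026]. Counterexamples of Murakami, recalled in [Biswas, 1996], have a compact torus as structure group, so they do not concern vector bundles.

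The weakest form of the question forgets the holomorphic structure of the bundle: is the underlying topological bundle flat? This holds on every Kähler surface (2.6). Our main result (theorem 3.7) is that it fails in general. There is a bundle of rank 135, on a smooth projective variety of any dimension at least 21, which has a holomorphic connection and is not topologically flat.

The starting point is the idea of [Michor, 1993], which rests on [Palais, 1957]. If the vertical vector fields of a system are complete and form a finite dimensional Lie algebra, then all its connections come from one principal bundle with finite dimensional structure group. We apply this to the two factors of a product separately (2.3). On a product of two curves it gives a positive answer to the topological question, equivariantly for finite groups which preserve the factors (2.4). As a consequence, bundles with holomorphic connections on Fermat surfaces are trivial (2.5). But the principal bundles of the two factors need not be compatible. We use this freedom to build a bundle on which the interchange of the factors has a larger trace than flatness allows.

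Lemma 3.5 adapts the duality argument of [Atiyah, 1957]. The use of the varieties of [Serre, 1958] to turn representations of finite groups into torsion invariants goes back to [Atiyah–Hirzebruch, 1962].

## 2. Connections along a factor

**2.1.** Bundles, homomorphisms and connections are holomorphic unless we say otherwise. A complex vector bundle is *topologically flat* if it is topologically isomorphic to a bundle with locally constant transition functions. If a finite group acts on a bundle which has a connection, then averaging gives an invariant connection.

Let $E$ be a vector bundle on a product $C\times B$. A *connection along $B$* is a $\mathbb C$-linear map of sheaves $\nabla:E\to \mathrm{pr}_B^*\Omega^1_B\otimes E$ with $\nabla(fs)=d_Bf\otimes s+f\nabla s$. A connection on $E$ is the same as a connection along $C$ together with a connection along $B$. No relation between the two is required.

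**2.2. The vertical vector fields.** Let $C$ be compact and connected, and put $E_y=E|_{C\times\{y\}}$. The algebra $\operatorname{End}E_y$ of global endomorphisms is finite dimensional. Its elements are linear, hence complete, vector fields on the total space of $E_y$. Two connections along $B$ differ by a one form with values in these algebras.

This is the situation of [Michor, 1993, 3.6], except that local triviality over $B$ is not given in advance. We therefore prove the version which we need, by the same method. For a principal bundle $P$ over $B$ whose structure group acts on a vector bundle $V$ over $C$, the associated bundle is written $P[V]$.

**2.3. Theorem.** *Let $C$ and $B$ be connected complex manifolds, $C$ compact. Let $E$ be a vector bundle on $C\times B$, and let $V=E_{y_0}$.*

1. *Suppose that $E$ has a connection along $B$. Then the isomorphisms $V\to E_y$ form a principal bundle $P$ over $B$ with the finite dimensional structure group $\operatorname{Aut}V$, and $E=P[V]$. Every connection along $B$ is induced from a principal connection on $P$.*
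2. *Conversely, suppose that $E=P[V]$ for a principal bundle $P$ whose structure group acts through a homomorphism to $\operatorname{Aut}V$. Then each principal connection on $P$ induces a connection along $B$.*

*Proof.* Parallel transport along a path in $B$ solves a linear differential equation depending holomorphically on $x\in C$. So it exists for all time and gives isomorphisms between the bundles $E_y$.

Cover $B$ by coordinate balls $B_\alpha$. Transport from $y_0$ to the centre of $B_\alpha$, and from there along the rays. This gives holomorphic isomorphisms $\mathrm{pr}_C^*V\to E|_{C\times B_\alpha}$. The transition functions are holomorphic maps into $\operatorname{Aut}V$, an open subset of the vector space $\operatorname{End}V$. They define $P$.

In these charts a connection along $B$ reads $d_B+A_\alpha$ with $A_\alpha\in\Omega^1(B_\alpha)\otimes\operatorname{End}V$. The transformation law for the $A_\alpha$ is that of a principal connection. This proves (1), and the same formulas read backwards prove (2). ∎

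**2.4. Theorem.** *Let a finite group $G$ act on compact connected Riemann surfaces $C$ and $B$, and diagonally on $C\times B$. Let $E$ be an equivariant vector bundle on $C\times B$ which has a connection. Then there is an equivariant vector bundle $E^\flat$ with an invariant flat connection such that the following hold.*

1. *$E$ and $E^\flat$ are equivariantly isomorphic as smooth bundles.*
2. *If $E^\flat$ is holomorphically trivial, then $E$ and $E^\flat$ are equivariantly isomorphic as holomorphic bundles.*

*Proof.* Let $V=E_{y_0}$. Let $\mathcal G$ be the group of pairs $(g,u)$, where $g\in G$ and $u$ is a bundle automorphism of $V$ covering the action of $g$ on $C$. By 2.3 all $E_y$ are isomorphic, so $\mathcal G$ is an extension of $G$ by $\operatorname{Aut}V$. It is a linear algebraic group, since it consists of the homogeneous units of the finite dimensional algebra $\bigoplus_g\operatorname{Hom}(V,g^*V)$.

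Let $P_y$ now be the set of pairs $(g,u)$ with $u:V\to E_y$ an isomorphism covering $g$. This is the principal bundle of 2.3 with structure group extended to $\mathcal G$, so it has a connection. The group $G$ acts on $P$ by composition from the left, and $E=P[V]$ equivariantly.

Write $\mathcal G=\mathcal L\ltimes\mathcal R$ with $\mathcal R$ the unipotent radical and $\mathcal L$ reductive [Mostow, 1956]. Put
$$P^\flat=P/\mathcal R,\qquad E^\flat=P^\flat\times_{\mathcal L}V .$$
Since $\mathcal R\subset\operatorname{Aut}V$, this is again an equivariant bundle on $C\times B$, and $E^\flat_y\cong V$.

*Claim 1. $E^\flat$ has an invariant flat connection.* The connections on $V$ form a nonempty finite dimensional affine space, on which $\mathcal L$ acts holomorphically. A maximal compact subgroup has a fixed point, and this point is then fixed by $\mathcal L$. The bundle $P^\flat$ has a $G$-invariant connection. Both connections are flat, because $C$ and $B$ are curves. So $E^\flat$ is glued from pullbacks of the flat bundle $V$ by locally constant automorphisms which preserve its connection, and $G$ respects this structure.

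*Claim 2. $P$ has a smooth $G$-invariant reduction to $\mathcal L$.* Let $\mathcal R=\mathcal R_0\supset\mathcal R_1\supset\cdots$ be the descending central series. Given an invariant reduction to $\mathcal L\mathcal R_i$, its reductions to $\mathcal L\mathcal R_{i+1}$ are the sections of an affine bundle with fibre $\mathcal R_i/\mathcal R_{i+1}$. A partition of unity and averaging give an invariant section.

The reduction of claim 2 maps isomorphically onto $P^\flat$, which proves (1). If $E^\flat$ is trivial, so is $V$. Then $\operatorname{Aut}V$ is a general linear group, $\mathcal R$ is trivial, and $E=E^\flat$. ∎

**2.5. Corollary.** *Let $X$ be a simply connected smooth projective surface which is birational to a quotient $(C\times B)/G$ as in 2.4. Then every vector bundle on $X$ with a connection is trivial. This applies to the Fermat surfaces of all degrees.*

*Proof.* Let $\mathbb E$ be such a bundle. Put $Y=C\times B$, and choose an equivariant sequence of blow ups $b:\tilde Y\to Y$ such that the invariant rational map $Y\dashrightarrow X$ becomes a morphism $f:\tilde Y\to X$.

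The pullback of $\mathbb E$ is defined on $Y$ outside finitely many points. Its reflexive extension $E$ is a vector bundle, to which the connection and the action extend by Hartogs' theorem. Outside the exceptional curves we have a parallel isomorphism $b^*E\cong f^*\mathbb E$. It extends across them, because it and its inverse solve regular linear differential equations on transversal discs.

So all stabilizers act trivially on the fibres of $b^*E$, and by 2.4(1) also on those of $b^*E^\flat$. Hence $b^*E^\flat$ descends to a local system on the normal surface $\tilde Y/G$. This surface is simply connected, because a resolution of it is birational to $X$. Thus $E^\flat$ has an invariant global frame. By 2.4(2) the same is true of $E$, and this frame descends to a frame of $\mathbb E$.

The Fermat surface of degree $m$ is simply connected, and it is birational to the quotient of the square of the Fermat curve by a diagonal action of $\mu_m$ [Shioda–Katsura, 1979]. ∎

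**2.6. Remark.** On a compact connected Kähler surface, a bundle $E$ of rank $r$ with a connection has $c_2=0$ and torsion $c_1$. In real dimension four these classes determine the topological type. So $E$ is topologically the sum of $\det E$ and a trivial bundle of rank $r-1$, and it is topologically flat.

## 3. A connection on the square of a curve

**3.1. The cubic.** Let $\zeta=e^{2\pi i/3}$, and let $W$ be the space of linear forms in $x_0,x_1,x_2$. Let $\Gamma\subset GL(W)$ be generated by $x_j\mapsto\zeta^jx_j$ and $x_j\mapsto x_{j+1}$, indices modulo 3. This is the Heisenberg group of order 27. Its centre is generated by $z=\zeta\cdot\mathrm{Id}$, and $W$ is its only irreducible representation on which $z$ acts by $\zeta$.

The group preserves the cubic $C_0=\{x_0^3+x_1^3+x_2^3=0\}$. The fixed points in $\mathbb P^2$ of the noncentral elements are the coordinate points and the points $(1:\zeta^a:\zeta^b)$. None of them lies on $C_0$. So $\Gamma/\langle z\rangle$, of order 9, acts freely on $C_0$.

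The bundles $\mathcal O(k)$ are equivariant, and $z$ acts on them by $\zeta^k$. We put
$$L=\mathcal O(4),\qquad F=L\oplus L,\qquad N=\mathcal O(-8),$$
and write $i_1,i_2:L\to F$ for the inclusions. Let $\underline W$ be the trivial bundle with fibre $W$. On all these bundles $z$ acts by $\zeta$.

The space $H^0(C_0,L)$ has dimension 12, so it is a sum of four copies of $W$. Let $t_1,\dots,t_4:\underline W\to L$ be a basis of the equivariant homomorphisms.

*At every $x\in C_0$ the maps $t_a$ have no common kernel.* Indeed, the orbit $O$ of $x$ has 9 points and $\deg L=12$, so $H^0(C_0,L)\to H^0(O,L|_O)$ is onto. By Frobenius reciprocity,
$$\operatorname{Hom}_\Gamma\bigl(W,H^0(O,L|_O)\bigr)=\operatorname{Hom}(W,L_x).$$
Hence the $t_a$ span $\operatorname{Hom}(W,L_x)$.

**3.2. An antisymmetric tensor.** Let $H$ be a vector space with basis $h_{ab}$, $1\le a,b\le 4$, on which all groups act trivially. For $1\le j\le8$ define $\varphi_j:\underline W\to F$ and $\psi_j:\underline W\to F\otimes H$ by
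$$\varphi_a=i_1t_a,\qquad \psi_a=\sum_b i_2t_b\otimes h_{ab},\qquad
\varphi_{4+b}=i_2t_b,\qquad \psi_{4+b}=-\sum_a i_1t_a\otimes h_{ab}.$$
They give homomorphisms $\varphi:\underline W\to F^{\oplus8}$ and $\psi:\underline W^{\oplus8}\to F\otimes H$.

Both are injective on every fibre. For $\varphi$ this is 3.1. The components of $\psi(w_1,\dots,w_8)$ are the $t_b(w_a)$ and the $-t_a(w_{4+b})$, so for $\psi$ it also follows from 3.1. Let $S\subset F\otimes H$ be the image of $\psi$, a trivial bundle of rank 24, and put $Q=(F\otimes H)/S$.

On $C_0\times C_0$ consider
$$\omega=\sum_{j=1}^8\varphi_j\boxtimes\psi_j=\sum_{a,b}\bigl(i_1t_a\boxtimes i_2t_b-i_2t_b\boxtimes i_1t_a\bigr)\otimes h_{ab}
\ :\ \underline W\boxtimes\underline W\to (F\boxtimes F)\otimes H .$$
At $(x,y)$ we have $\omega=(1\otimes\psi_y)\circ(\varphi_x\otimes1)$, so $\omega$ is injective on every fibre. It is equivariant for $\Gamma\times\Gamma$, and it changes sign when the two factors are interchanged.

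**3.3. The curve $C$ and the bundle $U$.** In this subsection $M$ stands for either of the bundles $F$ and $Q$.

First choose disjoint finite $\Gamma$-invariant sets $R_1,R_2\subset C_0$ so large that

(a) no nonzero homomorphism $L\to M$ vanishes on all of $R_1$, or on all of $R_2$.

Put $R=R_1\cup R_2$. Next choose a line bundle $J$ on $C_0$, pulled back from $C_0/\Gamma$, of degree so large that

(b) $H^0\bigl(C_0,\mathcal Hom(F\oplus N,M)\otimes J^{-1}(R)\bigr)=0$,

and that $J^2$ has an invariant section with simple zeros.

Let $q:C\to C_0$ be the double cover defined by this section. It is a smooth connected curve with an action of $\Gamma$, and $\Gamma/\langle z\rangle$ acts freely. We have $q_*\mathcal O_C=\mathcal O\oplus J^{-1}$. We use the same letters for bundles on $C_0$ and their pullbacks to $C$. By (b), all homomorphisms $F\to M$ and $N\to M$ over $C$ come from $C_0$.

The element $z$ acts trivially on $\mathcal Hom(N,F)\otimes J^{-1}(R)$. So this bundle has an invariant nowhere vanishing section $v$ over $R$ which takes values in the $j$-th summand of $F$ on $R_j$. Its coboundary is an invariant class
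$$e\in H^1\bigl(C_0,\mathcal Hom(N,F)\otimes J^{-1}\bigr)\subset H^1\bigl(C,\mathcal Hom(N,F)\bigr).$$
It defines an equivariant extension on $C$,
$$0\to F\to U\to N\to0 .$$
The bundle $U$ has rank 3 and degree 0, and $z$ acts on it by $\zeta$.

**3.4. Lemma.** *The bundle $U$ has a connection. Every homomorphism $U\to(U\otimes H)/S$ lifts to $U\otimes H$.*

*Proof.* We first show that *every homomorphism $U\to M$ vanishes on $F$.* Let $\gamma$ be its restriction to $F$. Then $\gamma_*e=0$. Now $\gamma$ comes from $C_0$, so $\gamma_*e$ is the coboundary of $\gamma\circ v$. By (b) this coboundary map is injective. Hence $\gamma\circ v=0$, and $\gamma=0$ by (a).

There are no nonzero homomorphisms $F\to N$, for reasons of degree. So an endomorphism $f$ of $U$ preserves $F$ and acts on $N$ by a scalar $c$. Then $f-c$ maps $U$ to $F$, so it vanishes on $F$ and has square zero. Thus $U$ is indecomposable. An indecomposable bundle of degree zero on a compact Riemann surface has a connection [Weil, 1938], [Atiyah, 1957].

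Now let $f:U\to(U\otimes H)/S$ be given. The target is an extension of $N\otimes H$ by $Q$. As before, $f$ induces a map $N\to N\otimes H$, which is given by some $h\in H$. The homomorphism $u\mapsto u\otimes h \bmod S$ lifts. After subtracting it we may assume that $f$ takes values in $Q$.

Then $f$ factors through a homomorphism $N\to Q$, which comes from $C_0$. On the elliptic curve $C_0$ we have
$$H^1\bigl(C_0,\mathcal Hom(N,S)\bigr)=H^1(C_0,\mathcal O(8))^{\oplus 24}=0 .$$
So this homomorphism lifts to $F\otimes H\subset U\otimes H$. ∎

**3.5. Lemma.** *Let $\mathcal V$ be a vector bundle with a connection on a compact Riemann surface, and let $S\subset\mathcal V$ be a subbundle. Suppose that $\operatorname{End}\mathcal V\to\operatorname{Hom}(\mathcal V,\mathcal V/S)$ is onto. Then every connection on $S$ extends to a connection on $\mathcal V$.*

*Proof.* Let $\nabla$ and $\nabla^S$ be connections on $\mathcal V$ and $S$. Their difference on $S$ is a section $\Theta$ of $\Omega^1\otimes\mathcal Hom(S,\mathcal V)$. By Serre duality the hypothesis says that
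$$H^1\bigl(\Omega^1\otimes\mathcal Hom(\mathcal V/S,\mathcal V)\bigr)\to H^1\bigl(\Omega^1\otimes\mathcal End\,\mathcal V\bigr)$$
is injective. By the long exact cohomology sequence, $\Theta$ extends to a section $\tilde\Theta$ of $\Omega^1\otimes\mathcal End\,\mathcal V$. Then $\nabla-\tilde\Theta$ extends $\nabla^S$. ∎

**3.6. Proposition.** *Let $G=(\Gamma\times\Gamma)\rtimes\langle\sigma\rangle$ act on $Y=C\times C$, where $\sigma$ interchanges the factors. There is a $G$-equivariant vector bundle $E$ of rank 135 on $Y$ with the following properties.*

1. *The elements $(z,1)$ and $(1,z)$ act on $E$ by $\zeta$.*
2. *At each point of the diagonal, $\sigma$ acts on the fibre of $E$ with trace 51.*
3. *$E$ has a connection.*

*Proof.* Using $F\subset U$, define $E$ by the exact sequence
$$0\to\underline W\boxtimes\underline W\xrightarrow{\ \omega\ }(U\boxtimes U)\otimes H\to E\to0 .$$
By 3.2 it is a vector bundle, of rank $9\cdot16-9=135$. Let $\sigma$ act on $U\boxtimes U$ by the flip, and on $\underline W\boxtimes\underline W$ by minus the flip. Then $\omega$ is $G$-equivariant, and (1) is clear. The flip on $\mathbb C^3\otimes\mathbb C^3$ has trace 3, so the trace in (2) is $3\cdot16+3=51$.

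For (3) we exhibit $E$ as an associated bundle over the second factor. Put $\mathcal V=U\otimes H$, of rank 48. Let $P_y$ be the set of linear isomorphisms
$$W^{\oplus8}\oplus\mathbb C^{24}\to\mathcal V_y$$
which agree with $\psi_y$ on $W^{\oplus8}$. These form a principal bundle $P$ over $C$. Its structure group consists of the linear automorphisms fixing $W^{\oplus8}$ pointwise.

This group acts on the bundle
$$V=\bigl(U\otimes(W^{\oplus8}\oplus\mathbb C^{24})\bigr)\big/(\varphi\otimes1)(\underline W\otimes W)$$
over the first factor, where we identify $U^{\oplus8}\otimes W$ with $U\otimes W^{\oplus8}$. The factorization $\omega=(1\otimes\psi)\circ(\varphi\otimes1)$ says that $E=P[V]$.

A principal connection on $P$ is the same as a connection on $\mathcal V$ which extends the trivial connection on $S\cong\underline W^{\oplus8}$. One exists by 3.4 and 3.5. By 2.3(2), $E$ has a connection along the second factor. Applying $\sigma$ gives a connection along the first factor, and the two together form a connection on $E$. ∎

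**3.7. Theorem.** *Let $r\ge135$, let $k$ be a positive integer with $3^k>r^2$, and let $n\ge2k+3$. Then there are a smooth connected complex projective variety $X$ of dimension $n$ and a holomorphic vector bundle $\mathbb E$ of rank $r$ on $X$ such that the following hold.*

1. *$\mathbb E$ has a holomorphic connection.*
2. *$\mathbb E$ is not topologically flat.*

*For $r=135$ one may take $k=9$ and any $n\ge21$.*

*Proof. Step 1. The variety.* Let $G$ and $Y$ be as in 3.6, and put $d=n-2$. By [Serre, 1958, proposition 15] there is a linear action of $G$ on a projective space $\mathbb P$ which preserves a smooth complete intersection $Z$ of dimension $d$ and is free on $Z$. By the Lefschetz theorem the pair $(\mathbb P,Z)$ is $d$-connected. In particular $Z$ is connected and simply connected. Put
$$X=(Y\times Z)/G .$$
The action is free, so $X$ is smooth and projective of dimension $n$.

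*Step 2. The bundle.* Let $E^{(r)}=E\oplus\mathcal O^{\oplus(r-135)}$, with the trivial action on the added summands. By 3.6 it has a connection, which we average over $G$. Its pullback to $Y\times Z$ descends, with the connection, to a bundle $\mathbb E$ on $X$.

This proves (1). Assertion (2) is proved in 4.4. ∎

## 4. Flat bundles and the flip

**4.1. The group $\Pi$.** Let $\tilde C$ be the universal cover of $C$. Let $\pi$ be the group of pairs consisting of an element of $\Gamma$ and a lift of its action to $\tilde C$. We regard $z$ as a central element of $\pi$, with the identity as its lift.

The $G$-equivariant local systems on $Y$ are the representations $\rho$ of
$$\Pi=(\pi\times\pi)\rtimes\langle\sigma\rangle .$$
The elements $(z,1)$, $(1,z)$ and $\sigma$ fix the diagonal of $\tilde C\times\tilde C$. So their actions on the fibre at a point of the diagonal of $Y$ are given by their images under $\rho$.

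**4.2. Lemma.** *Let $\rho$ be a finite dimensional complex representation of $\Pi$ in which $(z,1)$ acts by $\zeta$. Then*
$$|\operatorname{tr}\rho(\sigma)|\le\tfrac13\dim\rho .$$

*Proof.* We first show that *every character $\chi$ of $\pi$ is trivial on $z$.* It defines an equivariant line bundle of degree zero on $C$, on which $z$ acts by $\chi(z)=\zeta^j$, say. The tensor product of this bundle with $\mathcal O(-j)$ descends along the unramified covering $C\to C/\Gamma$ of degree 9. Since $\mathcal O(1)$ has degree 6 on $C$, the number $6j$ is divisible by 9. So $\chi(z)=1$.

Applying this to determinants, we see that every representation of $\pi$ in which $z$ acts by $\zeta$ has dimension divisible by 3.

Trace and dimension are additive along a composition series, so we may assume that $\rho$ is irreducible. If its restriction to $\pi\times\pi$ is reducible, then it is the direct sum of two subspaces which $\sigma$ interchanges, and the trace is zero.

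Otherwise the restriction is $\tau\boxtimes\tau'$ with $\tau$ and $\tau'$ irreducible. Conjugation by $\sigma$ shows that $\tau'\cong\tau$. By Schur's lemma $\rho(\sigma)$ is plus or minus the flip of $\tau\otimes\tau$. So $|\operatorname{tr}\rho(\sigma)|=\dim\tau$, while $\dim\rho=(\dim\tau)^2$ and $\dim\tau\ge3$. ∎

**4.3. Lemma.** *In the situation of 3.7, let $E'$ and $E''$ be $G$-equivariant complex vector bundles of rank $r$ on $Y$. Suppose that the bundles which they define on $X$ are topologically isomorphic. If $g\in G$ has order 2 or 3 and fixes $w\in Y$, then $g$ has the same trace on $E'_w$ and on $E''_w$.*

*Proof.* Let $\Lambda=\langle g\rangle$, let $\chi$ be a faithful character of $\Lambda$, and put $\lambda=\chi(g)$. Through $\chi$ the group $\Lambda$ acts freely on the sphere $S^{2k+1}\subset\mathbb C^{k+1}$.

The group $\Lambda$ has a fixed point in $\mathbb P$, which gives a constant equivariant map $S^{2k+1}\to\mathbb P$. The pair $(\mathbb P,Z)$ is $d$-connected with $d\ge2k+1$. Deforming over one free orbit of cells at a time, we obtain an equivariant map $f:S^{2k+1}\to Z$.

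The map
$$S^{2k+1}/\Lambda\to X,\qquad [s]\mapsto[w,f(s)],$$
pulls our two bundles back to the bundles associated with the representations $E'_w$ and $E''_w$. By [Atiyah, 1967, 2.7.6] the associated bundle construction gives an isomorphism
$$R(\Lambda)/(1-\chi)^{k+1}\cong K^0(S^{2k+1}/\Lambda),$$
where $R(\Lambda)$ is the representation ring. So the difference $\delta$ of the two traces lies in $(1-\lambda)^{k+1}\mathbb Z[\lambda]$.

Nonzero elements of $\mathbb Z[\lambda]$ have modulus at least 1. Both traces are sums of $r$ powers of $\lambda$, so $|\delta|\le r\,|1-\lambda|$. Since $|1-\lambda|^k\ge3^{k/2}>r$, it follows that $\delta=0$. ∎

**4.4. Rest of the proof of theorem 3.7.** Suppose that $\mathbb E$ is topologically isomorphic to a flat bundle.

*Step 3. The isotropy of the flat bundle.* The flat bundle lifts to an equivariant local system on $Y\times Z$. Since $Z$ is simply connected, this comes from an equivariant local system on $Y$, hence from a representation $\rho$ of $\Pi$ of dimension $r$.

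Apply 4.3 at a point of the diagonal to the elements $(z,z^{-1})$, $(z,1)$ and $\sigma$. By 3.6 we get
$$\operatorname{tr}\rho(z,z^{-1})=r,\qquad \operatorname{tr}\rho(z,1)=135\,\zeta+(r-135),\qquad \operatorname{tr}\rho(\sigma)=51+(r-135).$$

*Step 4. The contradiction.* The first equation gives $\rho(z,1)=\rho(1,z)$, so this operator commutes with $\rho(\Pi)$. An operator whose cube is the identity is determined up to conjugacy by its trace and the dimension. So by the second equation $\rho=\rho_1\oplus\rho_2$, where $(z,1)$ acts by $\zeta$ in $\rho_1$ and trivially in $\rho_2$, and $\dim\rho_1=135$. Lemma 4.2 yields
$$\operatorname{tr}\rho(\sigma)\le45+(r-135),$$
which contradicts the third equation. ∎

**4.5. Remarks.** The obstruction is topological. So $\mathbb E$ has no filtration by subbundles with flat quotients, and no deformation of the pair $(X,\mathbb E)$ carries a flat connection.

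The interchange of the factors is essential. By 2.4, applied to $\Gamma\times\Gamma$, the pullback of $\mathbb E$ to the double cover $(Y\times Z)/(\Gamma\times\Gamma)$ is topologically flat.

We do not claim that the rank 135 or the dimension 21 is minimal. The variety $X$ has infinite fundamental group. Whether a nontrivial bundle on a simply connected projective manifold can have a holomorphic connection is decided here only for the surfaces of 2.5.
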